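\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\BBB}{\mathcal{B}}
\newcommand{\DDD}{\mathcal{D}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\PPP}{\mathcal{P}}
\newcommand{\UUU}{\mathcal{U}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\epsilon}
\newcommand{\mukbm}{\mu_{\mathrm{KBM}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Wr}{Wr}

\title[The Central Limit Theorem in non-positive curvature]{The Central Limit Theorem with optimal rate for geodesic flows in non-positive curvature}
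\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37A50, 37D40, 37D25}

\begin{document}

\begin{abstract}
Let $M$ be a closed rank one manifold of non-positive curvature, of any dimension. We prove the Central Limit Theorem for H\"older observables with respect to the Knieper--Bowen--Margulis measure, and with respect to the uniform distribution on regular closed geodesics with length in $(T-\delta,T]$. In both cases the error is $O(T^{-1/2})$, and $\delta$ may shrink like any power of $T$. The variance vanishes exactly when the observable has the same average around every regular closed geodesic. The results hold for the equilibrium state of every H\"older potential with a pressure gap. We also count regular closed geodesics with a relative error smaller than any power of $T$.
\end{abstract}
\maketitle

\section{Introduction}

Time averages of a chaotic flow are expected to fluctuate like sums of independent random variables. For geodesic flow in negative curvature this is classical. The Central Limit Theorem (CLT) holds for equilibrium states \cite{Ra}, and also for randomly chosen closed geodesics \cite{La,CS}. On a rank one manifold of non-positive curvature, geodesics can linger in regions with no hyperbolicity. The first order theory survives: there is a unique measure of maximal entropy $\mukbm$ \cite{Kn}, potentials with a pressure gap have unique equilibrium states, and regular closed geodesics equidistribute \cite{BCFT}.

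Thompson and Wang \cite{TW} took up the second order theory, building on work of Denker, Senti and Zhang. They proved an asymptotic CLT for auxiliary measures $\nu_l\to\mukbm$. These are carried by orbits which shadow many independently chosen closed geodesics in turn, winding many times around each. Their theorem assumes a positive variance condition and has no rate. They left open the CLT for $\mukbm$ itself, and the description of the observables which satisfy the variance condition.

In this paper we prove the CLT for the invariant measure and for the closed geodesics themselves, with the optimal rate, and we determine when the variance is positive. We first fix notation. Let $M$ be a closed connected $C^\infty$ rank one manifold of non-positive curvature, with geodesic flow $(g_t)$ and singular set $\Sing\subset T^1M$. A closed geodesic means a primitive periodic orbit $\gamma$, of length $|\gamma|$. We write $\Per_R I$ for the set of regular closed geodesics with length in an interval $I$. For $f\colon T^1M\to\RR$, let $F(v,T)=\int_0^Tf(g_tv)\,dt$, and let $F(\gamma)$ be the integral of $f$ around $\gamma$. For a potential $\varphi$, define $\Phi$ likewise. Let $m_{T,\delta}$ be the probability measure on $\Per_R(T-\delta,T]$ with weights proportional to $e^{\Phi(\gamma)}$, and let $\mathcal N$ be the standard normal distribution function.

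\begin{thma}\label{A}
Let $\varphi$ be H\"older continuous with $P(\Sing,\varphi)<P(\varphi)$, and let $\mu$ be its equilibrium state. Let $f$ be H\"older continuous, and put $\bar f=\int f\,d\mu$.
\begin{enumerate}
\item The limit $\sigma^2=\lim_{T\to\infty}\frac1T\int(F(\cdot,T)-T\bar f)^2d\mu$ exists. It is zero if and only if $F(\gamma)/|\gamma|$ is the same for all regular closed geodesics $\gamma$.
\item If $\sigma>0$, then
\[
\sup_{a\in\RR}\left|\mu\left\{v:\frac{F(v,T)-T\bar f}{\sigma\sqrt T}\le a\right\}-\mathcal N(a)\right|=O(T^{-1/2}).
\]
\item Fix $A>0$. As $T\to\infty$, uniformly for $T^{-A}\le\delta\le1$, the variance of $F(\gamma)-|\gamma|\bar f$ under $m_{T,\delta}$ is $\sigma^2T+O(1)$, and if $\sigma>0$, then
\[
\sup_{a\in\RR}\left|m_{T,\delta}\left\{\gamma:\frac{F(\gamma)-|\gamma|\bar f}{\sigma\sqrt T}\le a\right\}-\mathcal N(a)\right|=O(T^{-1/2}).
\]
\end{enumerate}
\end{thma}

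The pressure gap always holds for $\varphi=0$, so the theorem is unconditional for $\mukbm$ and for uniformly distributed closed geodesics. In general the gap is necessary for $\varphi$ to have a unique and fully supported equilibrium state. The rate in (3) cannot be improved (\S\ref{s.sharp}). By (1), $\sigma>0$ outside a closed subspace of infinite codimension. In contrast with negative curvature, this subspace can contain functions which are not cohomologous to a constant by a continuous transfer function (Remark \ref{cylinder}).

The proof also gives an error term in the Margulis asymptotic, which is known in this setting from the work of Ricks \cite{Ri}. Let $h$ be the topological entropy.

\begin{thma}\label{B}
For every $A>0$, we have $\#\Per_R(0,T]=\mathrm{li}(e^{hT})+O(e^{hT}T^{-A})$.
\end{thma}

We mention the closest work since \cite{TW}. Buzzi, Crovisier and Sarig \cite{BCS} proved limit theorems for strongly positively recurrent diffeomorphisms. Versions of this property for flows appear in \cite{LL,BCLLY}. Li and Liu \cite{LL} verify it for smooth three-dimensional flows and potentials of small oscillation, which includes $\mukbm$ on surfaces, and prove rapid mixing for an open and dense set of such flows. That theory is a natural route to a qualitative form of (2) for surfaces, but we know of no earlier statement of (1)--(3). Lima, Matheus and Melbourne \cite{LMM} obtain superdiffusive limit laws on particular non-positively curved surfaces. For contact Anosov flows, Wu \cite{Wu} obtains an exponential error in the orbit count. We do not reach an exponential error in Theorem \ref{B}, and we do not treat the geometric potential, which is not known to be H\"older.

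Our method is to construct a cross-section whose \emph{first} return map is a full shift. This gives a tower in the sense of Young \cite{Yo} which counts each closed geodesic at most once. We use flow boxes defined by endpoints at infinity, as in \cite{Ri}, and adapt Rivera-Letelier's construction of nice sets \cite{RL}. Two difficulties remain. First, integrals over an excursion have unbounded distortion. Following an idea of \cite{BCFT}, we pay for this with a pressure gap, which leads to transfer operators on a weighted space. Second, a sharp cutoff in length requires cancellation at high frequencies. We use Dolgopyat's mechanism \cite{Do}, Liverani's comparison of temporal distance with the symplectic form \cite{Li}, and, like Stoyanov \cite{St}, linearization along Lyapunov regular orbits.

In \S\ref{s.back} we collect background. The return map is constructed in \S\ref{s.con}, and its transfer operators are studied in \S\ref{s.op} and \S\ref{s.high}. The limit theorems are proved in \S\ref{s.main}, and the criterion for positive variance in \S\ref{s.var}. In \S\ref{s.ext} we give consequences, including Theorem \ref{B}.

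\section{Background}\label{s.back}

\subsection{Pressure and closed geodesics}
For a compact invariant set $K$, the pressure $P(K,\varphi)$ is the supremum of $h_{\mu'}+\int\varphi\,d\mu'$ over invariant probability measures $\mu'$ on $K$, with $P(\emptyset,\varphi)=-\infty$. We write $P(\varphi)=P(T^1M,\varphi)$. The entropy $h_{\mu'}$ is upper semicontinuous in $\mu'$ \cite{Kn}.

\begin{theorem}[{\cite[Theorem A, Proposition 6.4]{BCFT}, \cite{CT}}]\label{known}
Let $\varphi$ be H\"older with $P(\Sing,\varphi)<P(\varphi)$. Then $\varphi$ has a unique equilibrium state $\mu$. It is ergodic, hyperbolic and fully supported, and it has the $K$-property, hence positive entropy. The series
\begin{equation}\label{series}
\sum_{\gamma\ \mathrm{regular}}\ \sum_{k\ge1}\frac1k e^{k(\Phi(\gamma)-s|\gamma|)}
\end{equation}
has abscissa of convergence $P(\varphi)$.
\end{theorem}

Regular closed geodesics of nearly equal length form separated sets \cite[\S2.3]{BCFT}. Hence the part of \eqref{series} with $\gamma\subset K$ converges for $s>P(K,\varphi)$.

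We subtract a constant from $\varphi$ so that $P(\varphi)=0$; the measures $m_{T,\delta}$ still refer to the original potential. Uniqueness, full support and upper semicontinuity give
\begin{equation}\label{gap}
P(K,\varphi)<0\quad\text{for every compact invariant }K\ne T^1M.
\end{equation}
A measure with $\int\varphi\,d\mu'\ge0$ would be an equilibrium state of zero entropy. By compactness, there is therefore $c>0$ with
\begin{equation}\label{neg}
\Phi(\gamma)\le-c|\gamma|\quad\text{for every closed geodesic }\gamma.
\end{equation}
We fix a common H\"older exponent $\alpha\in(0,1]$ for $\varphi$ and $f$. The letters $C$, $c$ and $\theta<1$ denote positive constants which may change from line to line.

\subsection{Geometry of the geodesic flow}
We refer to \cite{Ba,BCFT} for the following facts. Write $M=\Gamma\backslash X$ with $X$ simply connected, let $\pi$ be the footpoint map, and use the Sasaki metric on unit tangent bundles. The distance between two geodesics in $X$ is a convex function of time. The Busemann functions $\beta_\zeta$, $\zeta\in\partial X$, are $C^2$ and convex, with uniformly bounded Hessians.

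Stable and unstable Jacobi fields satisfy $J'=\UUU^sJ$ and $J'=\UUU^uJ$, where $\UUU^s\le0\le\UUU^u$ are the shape operators of the horospheres. These depend continuously on $v\in T^1M$. Let $\lambda(v)$ be the smallest of the eigenvalues of $\UUU^u$ and $-\UUU^s$. An orbit is regular if and only if $\lambda>0$ somewhere on it \cite[\S3]{BCFT}.

There are only countably many regular closed geodesics. We may thus fix $v_0\in T^1X$ with $\lambda(v_0)>0$ whose image in $T^1M$ is not periodic. Let $o=\pi v_0$, and let $\xi_0,\eta_0\in\partial X$ be the backward and forward endpoints of $v_0$.

\begin{lemma}\label{contract}
There are $\eps_0>0$ and a continuous $\kappa\colon T^1M\to[0,\infty)$ with $\kappa(v_0)>0$ such that the following holds. Let $v,v'\in T^1X$ lie on one strong stable leaf, put $D(t)=d(\pi g_tv,\pi g_tv')$, and suppose $D(0)\le\eps_0$. If $t\ge0$ and $d(w,g_tv)\le\eps_0$, then
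\[
d(g_tv,g_tv')\le CD(t),\qquad D'(t)\le-\kappa(w)D(t),\qquad D(t)\le\frac{D(0)}{1+t\kappa(w)}.
\]
The same holds for unstable leaves in reversed time.
\end{lemma}

\begin{proof}
Both vectors belong to the field $-\nabla\beta$ for one Busemann function $\beta$. This field is Lipschitz, which gives the first bound. Let $c$ be the unit speed segment joining the footpoints at time $t$. The first variation formula gives $D'(t)=-\int\mathrm{Hess}\,\beta(\dot c,\dot c)\le0$. As $\beta$ takes the same value at both ends of $c$, Rolle's theorem gives $|\langle\nabla\beta,\dot c\rangle|\le CD(t)$. So if $\eps_0$ is small and $w$ is near a translate of $v_0$, the integrand is at least $\lambda(v_0)/2$. A bump function $\kappa\le\lambda(v_0)/2$ at $v_0$ then satisfies the second bound. The third follows from the convexity inequality $D(0)\ge D(t)-tD'(t)$.
\end{proof}

\section{Construction of a return map}\label{s.con}

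\subsection{A Markov cross-section}
Let $S$ be the set of $v\in T^1X$ such that $\pi v$ is the point nearest to $o$ on the geodesic of $v$. This is a smooth hypersurface which each orbit crosses once, transversally. By \cite[Lemma III.3.1]{Ba}, there are compact neighborhoods $U^-$ of $\xi_0$ and $U^+$ of $\eta_0$ such that each $(\xi,\eta)\in U^-\times U^+$ is joined by a unique geodesic. This geodesic is regular, and its crossing $v(\xi,\eta)\in S$ is continuous in $(\xi,\eta)$. We shrink $U^\pm$ so that $d(v(\xi,\eta),v_0)$ is always much smaller than $\eps_0$, $1$, and the injectivity radius. Put
\[
d_+(\eta,\eta')=\sup_{\xi\in U^-}d(v(\xi,\eta),v(\xi,\eta')),
\]
and define $d_-$ on $U^-$ symmetrically. These metrics induce the usual topologies. For small $\rho$, let $U^-_\rho$ and $U^+_\rho$ be the open $\rho$-balls about $\xi_0$ and $\eta_0$, and let $S_\rho=v(U^-_\rho\times U^+_\rho)$. In this section, constants $C$ do not depend on $\rho$.

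Call $a\in\Gamma$ a \emph{return} of a set $B\subset S$ if $g_tB\cap aB\neq\emptyset$ for some $t>0$. Write $|a|=d(o,ao)$ and $\theta_0=2^{-7/\alpha}$. Since $v_0$ is not periodic, the least return time of $S_{4\rho}$ tends to infinity as $\rho\to0$.

\begin{lemma}\label{returns}
If $\rho$ is small, every return $a$ of $S_{4\rho}$ satisfies $aU^+\subset U^+$ and $a^{-1}U^-\subset U^-$, and these two maps are $\theta_0$-Lipschitz for $d_\pm$. For all $(\xi,\eta)\in U^-\times U^+$,
\begin{equation}\label{forward}
a\,v(a^{-1}\xi,\eta)=g_tv(\xi,a\eta)\quad\text{for some $t$ with }|t-|a||\le1.
\end{equation}
\end{lemma}

\begin{proof}
Take $v=v(\xi_1,\eta_1)\in S_{4\rho}$ and $t_1>0$ with $g_{t_1}v\in aS_{4\rho}$. For $\eta\in U^+$, the vector $a\,v(a^{-1}\xi_1,\eta)$ is close to $g_{t_1}v$ and has the same backward endpoint. After a short flow the two lie on one unstable leaf. By Lemma \ref{contract} with $w=v_0$, the geodesic from $\xi_1$ to $a\eta$ has a tangent vector within $C/t_1$ of $v$. This vector tends to $v_0$ as $\rho\to0$, uniformly in $a$ and $\eta$, so $a\eta\in U^+$. Symmetrically $a^{-1}U^-\subset U^-$.

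The two vectors in \eqref{forward} are tangent to the same geodesic, near $ao$ and $o$ respectively. We have $t>0$ because $v(\xi,a\eta)$, like $v$, points approximately towards $ao$. Finally, apply Lemma \ref{contract} to $a\,v(a^{-1}\xi,\eta)$ and $a\,v(a^{-1}\xi,\eta')$. Projection to $S$ along the flow is Lipschitz near $v_0$, so $d(v(\xi,a\eta),v(\xi,a\eta'))\le Cd_+(\eta,\eta')/|a|$ for every $\xi\in U^-$. The argument for $d_-$ is the same.
\end{proof}

\begin{proposition}\label{markov}
For small $\rho$ there are open sets $U^\pm_\rho\subset B^\pm\subset U^\pm_{2\rho}$ such that every return $a$ of $B=v(B^-\times B^+)$ satisfies $aU^+_{3\rho}\subset B^+$ and $a^{-1}U^-_{3\rho}\subset B^-$.
\end{proposition}

\begin{proof}
Let $\mathcal R$ be the set of returns of $S_{2\rho}$. For $a\in\mathcal R$, the sets $aU^+_{4\rho}$ and $a^{-1}U^-_{4\rho}$ have diameter at most $8\theta_0\rho<\rho$. They therefore lie in $U^+_{3\rho}$ and $U^-_{3\rho}$. Call $\beta_{\xi_0}(ao)$ the height of $a$.

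Suppose that $a\ne a'$ lie in $\mathcal R$, that $\eta\in aU^+_{4\rho}\cap a'U^+_{4\rho}$, and that $a$ is no higher than $a'$. The geodesic from $\xi_0$ to $\eta$, parametrized by $\beta_{\xi_0}$, crosses the disjoint sets $aS_{4\rho}$ and $a'S_{4\rho}$ at times within $1$ of the two heights. Return times are long, so it crosses $aS_{4\rho}$ first. Thus $a^{-1}a'$ is a return of $S_{4\rho}$.

We claim that a finite family of sets $aU^+_{3\rho}$, $a\in\mathcal R$, with connected intersection graph is contained in $a_1U^+_{4\rho}$, where $a_1$ is any lowest member. Remove $a_1$. By induction, each remaining component lies in $a'U^+_{4\rho}$ for one of its members $a'$, and this set meets $a_1U^+_{3\rho}$. So $a_1^{-1}a'$ is a return of $S_{4\rho}$. Hence $a_1^{-1}a'U^+_{4\rho}$ is a subset of $U^+$ of diameter less than $\rho$ which meets $U^+_{3\rho}$. It lies in $U^+_{4\rho}$, proving the claim.

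Let $B^+$ be the union of $U^+_\rho$ and all sets $aU^+_{3\rho}$, $a\in\mathcal R$, which are linked to it by a finite chain of overlapping sets of this form. By the claim each chain has diameter less than $\rho$, so $B^+\subset U^+_{2\rho}$. Define $B^-$ symmetrically. If $a$ is a return of $B$, then $a\in\mathcal R$ and $aU^+_{3\rho}$ meets $B^+$. So it is one of the sets in the union. The same applies to $a^{-1}U^-_{3\rho}$.
\end{proof}

Let $a$ be a return of $B$. By Proposition \ref{markov} and \eqref{forward}, the forward orbit of $v(\xi,\eta)\in B$ meets $aB$ if and only if $\eta\in aB^+$. It meets another translate of $B$ on the way if and only if $a$ is a product of two returns. Let $\AAA$ be the set of returns which are not such products. Identify $B$ with its image in $T^1M$. Then the sets $aB^+$, $a\in\AAA$, are disjoint, and the first return map is $v(\xi,\eta)\mapsto v(a^{-1}\xi,a^{-1}\eta)$ for $\eta\in aB^+$.

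For $x\in\AAA^\ZZ$, define
\[
\{\xi(x)\}=\bigcap_{n\ge1}x_{-1}^{-1}\cdots x_{-n}^{-1}B^-,\qquad\{\eta(x)\}=\bigcap_{n\ge0}x_0\cdots x_nB^+.
\]
The intersections are nonempty since $a\overline{B^+}\subset B^+$ and $a^{-1}\overline{B^-}\subset B^-$. The map $x\mapsto v(x):=v(\xi(x),\eta(x))$ is a bijection onto the set of vectors in $B$ which return infinitely often in both time directions. It conjugates the shift $\tau$ to the first return map. The return time $r(x)$ is within $1$ of $|x_0|$.

The set $\mathcal O=g_{(-1,1)}B$ is an open neighborhood of $v_0$. Hence the set $K$ of orbits which miss $B$ is compact and satisfies \eqref{gap}. By recurrence and full support of $\mu$, the points $v(x)$ are dense in $B$.

\subsection{Basic estimates}
Write $f^{[u]}(x)=F(v(x),ur(x))$ for $0\le u\le1$, and $\hat f=f^{[1]}$. For $a\in\AAA$, let $v_a$ be the vector coded by the constant sequence $a$, and let $r_a$ be its period. Put $q(a)=e^{\Phi(v_a,r_a)}$ and
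\[
Q(a)=1+\int_0^{r_a}\Big(e^{-\alpha\int_0^t\kappa(g_sv_a)ds}+e^{-\alpha\int_t^{r_a}\kappa(g_sv_a)ds}\Big)dt.
\]

\begin{lemma}\label{distortion}
If $k\geq 0$ and $x_i=y_i$ for $|i|\le k$, then
\[
|f^{[u]}(x)-f^{[u]}(y)|\le C\|f\|_{C^\alpha}\,\rho^\alpha2^{-7k}Q(x_0).
\]
\end{lemma}

\begin{proof}
Let $z$ have the negative coordinates of $y$ and the other coordinates of $x$. By convexity, all three orbits stay $C\rho$-close to that of $v_{x_0}$ until they return. The vectors $v(x),v(z)$ have the same forward endpoint and are $4\rho\theta_0^k$-close. After a time shift of size $O(\rho\theta_0^k)$, Lemma \ref{contract} bounds their distance at time $t$ by $C\rho\theta_0^k\exp(-\int_0^t\kappa(g_sv_{x_0})ds)$. In particular their return times differ by $O(\rho\theta_0^k)$. Integrating the H\"older bound for $f$ compares $x$ with $z$. To compare $z$ with $y$, argue backwards from $v(\tau z)$ and $v(\tau y)$.
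\end{proof}

\begin{lemma}\label{tails}
There are $c_0>0$, independent of $\rho$, and $c_1=c_1(\rho)>0$ such that $\omega(a)=c_0Q(a)+c_1|a|$ satisfies $\sum_{a\in\AAA}q(a)e^{2\omega(a)}<\infty$.
\end{lemma}

\begin{proof}
Let $K_0$ be the set of orbits on which $\kappa$ vanishes. It does not depend on $\rho$. By \eqref{gap} we can fix $c_0>0$ with $P(K_0,\varphi)+4c_0<0$. For $R>0$ let $\Xi_R(v)=\exp(-\alpha\int_0^R\kappa(g_sv)ds)$. Then
\begin{equation}\label{Qbound}
Q(a)\le1+2R+2\int_0^{r_a}\Xi_R(g_tv_a)\,dt.
\end{equation}
Put $\varphi_R=\varphi+4c_0\Xi_R$, and let $\mu'$ be an invariant measure on $K$. As $R\to\infty$, recurrence shows that $h_{\mu'}+\int\varphi_R\,d\mu'$ decreases to $h_{\mu'}+\int\varphi\,d\mu'+4c_0\mu'(K_0)$. This is negative, as one sees by splitting $\mu'$ into its parts on and off $K_0$. By upper semicontinuity and compactness, we can fix $R$ with $P(K,\varphi_R)<0$.

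Consider the vectors $v_a$ with $n\le|a|<n+1$, and a small $\eps>0$. If the orbits of $v_a,v_{a'}$ stay $\eps$-close for time $n$, then $d(ao,a'o)\le10$. So these vectors split into boundedly many $(n,\eps)$-separated sets. Their orbit segments of length $n$ spend a bounded time in $\mathcal O$, so every limit of averages along them is carried by $K$. The second half of the proof of the variational principle \cite[Theorem 9.10]{Wa} gives
\[
\limsup_{n\to\infty}\frac1n\log\sum_{n\le|a|<n+1}\exp\int_0^{r_a}\varphi_R(g_tv_a)\,dt\le P(K,\varphi_R)<0.
\]
Together with \eqref{Qbound}, this proves the lemma for small $c_1$.
\end{proof}

Let $\HHH$ be the space of $G\colon\AAA^\ZZ\to\mathbb C$ for which there is $N$ such that $|G(x)|\le N\omega(x_0)$, and $|G(x)-G(y)|\le N2^{-7k}\omega(x_0)$ whenever $x_i=y_i$ for $|i|\le k$. The least such $N$ is the norm. By Lemma \ref{distortion}, $r$ and the functions $f^{[u]}$ form a bounded subset of $\HHH$. Moreover
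\begin{equation}\label{small}
\varphi_*(x):=\hat\varphi(x)-\log q(x_0)\quad\text{satisfies}\quad\|\varphi_*\|_\HHH\le C\rho^\alpha/c_0.
\end{equation}

\section{Transfer operators}\label{s.op}

\subsection{A weighted space}
For a one-sided sequence $x=(x_k)_{k\ge0}$, put $W(x)=\sum_k4^{-k}\omega(x_k)$, so that $W(ax)=\omega(a)+W(x)/4$. Let $\Omega=\{W<\infty\}$. The sets $\{W\le R\}$ are compact in the product topology, since $\omega$ has finite sublevel sets. Write $x\sim_ny$ if the first $n\ge0$ coordinates agree, and put $V(x,y)=e^{W(x)}+e^{W(y)}$.

We use two Banach spaces of functions on $\Omega$. The norm of $\psi\in\PPP$ is the least $N$ such that
\[
|\psi|\le NW,\qquad|\psi(x)-\psi(y)|\le N4^{-n}(W(x)+W(y))\quad\text{for }x\sim_ny.
\]
The norm of $u\in\BBB$ is $|u|_0+|u|_1$, where
\[
|u|_0=\sup|u|e^{-W},\qquad|u|_1=\sup_n\sup_{x\sim_ny}2^n|u(x)-u(y)|/V(x,y).
\]
If $u$ lies in either space, then
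\begin{equation}\label{cont}
u(y_0\cdots y_{k-1}x)\to u(y)\quad\text{as }k\to\infty,\text{ for all }x,y\in\Omega.
\end{equation}

We pass from $\HHH$ to $\PPP$ by a form of Sinai's reduction. Fix a letter $a_*$. For $G\in\HHH$, evaluate $G$ after replacing the coordinates outside $[-k,k]$ by $a_*$, and take successive differences in $k$. This gives $G=\sum_{k\ge0}G_k$, where $G_k$ depends only on the coordinates in $[-k,k]$, and
\begin{equation}\label{pieces}
|G_k(x)|\le2^{7-7k}\|G\|_\HHH\,\omega(x_0),\qquad\|G_k\circ\tau^k\|_\PPP\le2^{7-k}\|G\|_\HHH.
\end{equation}
So $G^+=\sum_kG_k\circ\tau^k$ lies in $\PPP$. Its Birkhoff sums $S_nG^+$ agree with $S_nG$ at points of period $n$. Using \eqref{small}, we now fix $\rho$ so small that $\psi_*=\varphi_*^+$ has norm less than $1/8$.

For $\psi\in\DDD:=\{\psi\in\PPP:\|\re\psi\|<1/4\}$ and a word $w=w_0\cdots w_{k-1}$, whose length we denote by $\#w$, define
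\[
L_\psi u(x)=\sum_{a\in\AAA}q(a)e^{\psi(ax)}u(ax),\qquad E_w(x)=e^{S_k\psi(wx)}\prod_iq(w_i).
\]
Thus $E_w=L_\psi^k1_{[w]}$, where $[w]$ is the cylinder of $w$. Lemma \ref{tails} gives, for $x\sim_ny$,
\begin{equation}\label{onestep}
|L_\psi u|\le C|u|_0e^{W/2},\qquad\sum_a|E_a(x)-E_a(y)|e^{W(ay)}\le C\|\psi\|4^{-n}V(x,y).
\end{equation}
Let $R_k=|L^k_{\re\psi}e^W|_0$, the norm of $L_{\re\psi}^k$ for $|\cdot|_0$, and let $R_{-1}=1$. We have $W(wy)\le W(wx)+W(y)/4$ for nonempty $w$. So the first bound in \eqref{onestep} gives $\sum_{\#w=k}|E_w(x)|V(wx,wy)\le CR_{k-1}V(x,y)$. Iterating the identity
\[
L_\psi u(x)-L_\psi u(y)=\sum_aE_a(x)\big(u(ax)-u(ay)\big)+\sum_a\big(E_a(x)-E_a(y)\big)u(ay),
\]
we obtain the Lasota--Yorke inequality
\begin{equation}\label{LY}
|L_\psi^ku|_1\le C2^{-k}R_{k-1}|u|_1+C\|\psi\|\,|u|_0\sum_{0\le i<k}4^{-i}R_{i-1}R_{k-1-i}.
\end{equation}
In particular $\psi\mapsto L_\psi$ is locally bounded in the operator norm on $\BBB$. Each $L_\psi u(x)$ is holomorphic in $\psi$, so this map is holomorphic.

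\begin{lemma}\label{RPF}
For real $\psi\in\DDD$ there are $\Lambda_\psi>0$, a strictly positive $u_\psi\in\BBB$, and a measure $\mm_\psi$ on $\Omega$ with $\mm_\psi(e^W)<\infty$ and $\mm_\psi(u_\psi)=1$, such that
\[
\|\Lambda_\psi^{-k}L_\psi^ku-\mm_\psi(u)u_\psi\|\le C\theta^k\|u\|.
\]
\end{lemma}

\begin{proof}
Write $L=L_\psi$ and $\Lambda=\lim R_k^{1/k}$. Evaluation at a fixed point of $\tau$ shows $\Lambda>0$. Since $e^{W/2}\in\BBB$, \eqref{onestep} and \eqref{LY} show that $\Lambda$ is the spectral radius on $\BBB$. By \eqref{onestep} and Arzel\`a--Ascoli on the sets $\{W\le R\}$, the image of the unit ball of $\BBB$ under $L$ is precompact for $|\cdot|_0$. By Hennion's theorem \cite{He}, this and \eqref{LY} bound the essential spectral radius by $\Lambda/2$.

For $|z|>\Lambda$ we have $|(z-L)^{-1}u|\le(|z|-L)^{-1}|u|$ pointwise. So $\Lambda$ is a pole of the resolvent, of maximal order among the poles of that modulus. Its leading Laurent coefficient $\Pi$ is a positive operator with $L\Pi=\Pi L=\Lambda\Pi$. Choose $u_1\ge0$ and $x$ with $\Pi u_1(x)>0$, and put $u_\psi=\Pi u_1$ and $\mm(u)=\Pi u(x)$. If $u_j\downarrow0$ pointwise, with $u_j\in\BBB$, then $|Lu_j|_0\to0$ by Dini's theorem and \eqref{onestep}. Hence $\mm(u_j)=\Lambda^{-2}\mm(L^2u_j)\to0$. By Daniell's theorem $\mm$ is a measure, and $\mm(e^W)<\infty$ by \eqref{onestep}.

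If $u\in\BBB$ is nonnegative and not zero, \eqref{cont} shows that at each point $L^ku>0$ for large $k$. Thus $\mm(u)>0$, and $u_\psi>0$ everywhere. In particular $\Pi^2\ne0$, so the pole is simple. Finally let $Lu=zu$ with $|z|=\Lambda$ and $u\neq0$. Then $L|u|\ge\Lambda|u|$, and integration against $\mm$ forces equality. So $|u|>0$, and equality in the triangle inequality gives $(u/|u|)(wx)=(z/\Lambda)^{\#w}(u/|u|)(x)$ for all $w,x$. By \eqref{cont}, $z=\Lambda$ and $u$ has constant argument. Thus $\mm$ vanishes on no eigenfunction for $\Lambda$, and the eigenspace is a line. It remains to normalize.
\end{proof}

By analytic perturbation theory, for complex $\psi$ near a real $\psi_1\in\DDD$ we have
\begin{equation}\label{pert}
L_\psi^k=\Lambda_\psi^k\Pi_\psi+O((\theta\Lambda_{\psi_1})^k),
\end{equation}
where $\Lambda_\psi$ and the rank one projection $\Pi_\psi$ are holomorphic in $\psi$. With \eqref{onestep}, this gives $R_k\le C\Lambda_{\re\psi}^k$, locally uniformly in $\re\psi$.

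\begin{lemma}\label{products}
Let $\mathcal L$ be an operator with bounded powers, and let $\|\mathcal L_j-\mathcal L\|\le C2^{-j}$. Then the products $\mathcal L_i\mathcal L_{i+1}\cdots\mathcal L_k$ are uniformly bounded. If $\mathcal L^k$ converges exponentially fast, then so does $\mathcal L_1\cdots\mathcal L_k$.
\end{lemma}

\begin{proof}
Expanding in the differences $\mathcal L_j-\mathcal L$ bounds each product by $C\prod_j(1+C2^{-j})$. If $\Pi=\lim\mathcal L^k$ and $k'\ge2k$, then $\mathcal L_1\cdots\mathcal L_{k'}=\mathcal L_1\cdots\mathcal L_k\Pi+O(2^{-k}+\theta^k)$.
\end{proof}

\subsection{Periodic points}
Put $Z_n(\psi)=\sum_{\#w=n}E_w(w^\infty)$. We adapt the telescoping argument of Ruelle \cite{Ru}.

\begin{lemma}\label{trace}
Let $\psi_1\in\DDD$ be real. For $\psi$ near $\psi_1$ we have $Z_n(\psi)=\Lambda_\psi^n+O((\theta\Lambda_{\psi_1})^n)$. If $\Lambda_{\psi_1}=1$, then for all $\psi$ with $\re\psi=\psi_1$,
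\begin{equation}\label{tracebound}
|Z_n(\psi)|\le C(1+\|\psi\|)\sum_{k=0}^n2^{-k}\|L_\psi^{n-k}\|.
\end{equation}
\end{lemma}

\begin{proof}
For $\#w=k$, put $x_w=wa_*^\infty$ and $W^-(w)=\sum_{i=1}^k4^{1-i}\omega(w_{k-i})$. Summing the variation bounds for $\psi$ gives, for $x\sim_ny$,
\[
|S_k\psi(wx)-S_k\psi(wy)|\le\|\psi\|4^{-n}\big(W^-(w)+W(x)+W(y)\big),
\]
and likewise for $\re\psi$. With $N_w=|E_w(x_\emptyset)|e^{W^-(w)/2}$, it follows that $|E_w|\le CN_we^{W/2}$ and
\begin{equation}\label{Ew}
|E_w(x)-E_w(y)|\le C\|\psi\|N_w4^{-n}\big(e^{W(x)/2}+e^{W(y)/2}\big).
\end{equation}
Let $\mathcal L_i$ be the operator $L_{\re\psi}$ with $q(a)$ replaced by $q(a)\exp(4^{1-i}\omega(a)/2)$. By Lemma \ref{tails}, it differs from $L_{\re\psi}$ by $O(4^{-i})$ for the norm $|\cdot|_0$. Lemma \ref{products} gives
\begin{equation}\label{Nw}
\sum_{\#w=k}N_we^{W(x_w)}=(\mathcal L_1\cdots\mathcal L_ke^W)(x_\emptyset)\le C\Lambda_{\re\psi}^k.
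\end{equation}
Let $\ell_w(u)=u(x_w)-u(x_{w'})$, where $w'$ is $w$ without its last letter. Then $\|\ell_w\|\le C2^{-\#w}e^{W(x_w)}$. Since $W(w^\infty)\le\frac43W(x_w)$, \eqref{Ew} and \eqref{Nw} let us replace $w^\infty$ by $x_w$ in $Z_n$. Telescoping the quantities $\sum_{\#w=k}L_\psi^n1_{[w]}(x_w)$ in $k$, we get
\[
Z_n(\psi)=L_\psi^n1(x_\emptyset)+\sum_{k=1}^n\sum_{\#w=k}\ell_w(L_\psi^{n-k}E_w)+O\big(\|\psi\|4^{-n}\Lambda_{\re\psi}^n\big).
\]
Here $\sum_{\#w=k}\|\ell_w\|\|E_w\|\le C(1+\|\psi\|)2^{-k}\Lambda_{\re\psi}^k$, which proves \eqref{tracebound}.

For $\psi$ near $\psi_1$, inserting \eqref{pert} gives $Z_n(\psi)=c(\psi)\Lambda_\psi^n+O((\theta\Lambda_{\psi_1})^n)$, with the holomorphic coefficient $c(\psi)=\lim_k\sum_{\#w=k}\Pi_\psi1_{[w]}(x_w)$. For real $\psi$, this is $\lim_k\sum_{\#w=k}u_\psi(x_w)\mm_\psi[w]=1$ by dominated convergence. Hence $c\equiv1$.
\end{proof}

\subsection{Identifying the equilibrium state}
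We write $L_{s,z}$, $\Lambda(s,z)$ and $Z_n(s,z)$ for the objects attached to $\psi=\psi_*+(-sr+z\hat f)^+$. At $(0,0)$ we write $L$, $u_*$ and $\mm$. Let $\nu$ denote the $\tau$-invariant probability measure $u_*\mm$, and also its extension to $\AAA^\ZZ$. It is mixing by Lemma \ref{RPF}. We have $\nu(e^{W/2})<\infty$, so $r$ has an exponential moment. Put $\bar r=\int r\,d\nu$. The coding gives
\begin{equation}\label{zeta}
\sum_{n\ge1}\frac{Z_n(s,z)}n=\sum_{\gamma\not\subset K}\sum_{k\ge1}\frac1ke^{k(\Phi(\gamma)-s|\gamma|+zF(\gamma))},
\end{equation}
and all the geodesics on the right are regular.

\begin{proposition}\label{identify}
We have $\Lambda(0,0)=1$. The function $\wp(z)=P(\varphi+zf)$ extends holomorphically near $0$, with $\wp'(0)=\bar f$. Near $(0,0)$, the function $1-\Lambda(s,z)$ is $s-\wp(z)$ times a nonvanishing holomorphic function. The measure $\mu$ is the normalized suspension of $\nu$ under $r$.
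\end{proposition}

\begin{proof}
For small real $z$, both $\Sing$ and $K$ have less than full pressure for $\varphi+zf$. By Theorem \ref{known}, \eqref{zeta} has abscissa of convergence $P(\varphi+zf)$. By Lemma \ref{trace}, for small real $s$ it converges if $\Lambda(s,z)<1$ and diverges if $\Lambda(s,z)>1$. So $\Lambda(P(\varphi+zf),z)=1$. At the origin $\partial_s\Lambda=-\bar r\neq 0$ and $\partial_z\Lambda=\int\hat f\,d\nu$. The implicit function theorem gives the extension, the factorization, and $\wp'(0)=\bar r^{-1}\int\hat f\,d\nu$.

On the other hand $\wp(z)\ge z\bar f$ for real $z$, with equality at $0$, so $\wp'(0)=\bar f$. Thus $\int f\,d\mu=\bar r^{-1}\int\hat f\,d\nu$ for every $\alpha$-H\"older $f$, which identifies $\mu$.
\end{proof}

For $(s,it)$ near the origin with $t$ real and $\re s>0$, we have $|\Lambda(s,it)|\le\Lambda(\re s,0)<1$. In particular $\re\wp(it)\le0$.

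\section{Cancellation at high frequencies}\label{s.high}

We now estimate $L^n_{ib,it}$ for real $b$ away from zero. The cancellation comes from groups of four orbits, obtained by altering a sequence in two distant places.

\begin{definition}
A \emph{$C$-switch of length $n$} consists of a positive integer $k_0\le C$, a compact set $Y\subset\AAA^\ZZ$ with $\nu(Y)\ge1/C$, and two replacement words of length $k_0$, as follows. All points of $Y$ carry the same word in the block $[-k_0,0)$ and the same word in the block $[n,n+k_0)$, and each of these differs from its replacement. For $x\in Y$ and $i,j\in\{0,1\}$, let $x^{ij}$ be $x$ with the first block replaced if $i=1$ and the second if $j=1$. We require
\begin{equation}\label{tame}
\sum_{l\in\ZZ}4^{-|l|}\big(\omega(x^{ij}_l)+\omega(x^{ij}_{n+l})\big)\le C.
\end{equation}
For $G\in\HHH$ and $x\in Y$, put $\Delta_G(x)=\sum_{l\in\ZZ}\sum_{i,j}(-1)^{i+j}G(\tau^lx^{ij})$.
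\end{definition}

A term $G_k\circ\tau^l$ contributes to $\Delta_G$ only if its window $[l-k,l+k]$ meets both blocks. This forces $k>n/2$ and $|l|\le k$. So \eqref{pieces} and \eqref{tame} give
\begin{equation}\label{DeltaG}
|\Delta_G|\le C'4^{-n}\|G\|_\HHH.
\end{equation}

\begin{lemma}\label{switch}
There is $\chi_*>0$ with the following property. For every $\eps>0$ there is $C$ such that, for all large $n$, some $C$-switch of length $n$ satisfies
\[
e^{-(\chi_*+\eps)n}\le|\Delta_r|\le e^{-(\chi_*-\eps)n}\quad\text{on }Y.
\]
\end{lemma}

\begin{proof}
Let $A_t(v)$ be the map $J(0)\mapsto J(t)$ on stable Jacobi fields along the geodesic of $v$. Let $-\chi$ be its top Lyapunov exponent for $\mu$. Since $\mu$ is hyperbolic, $\chi>0$. The Wronskian $\Wr(J_1,J_2)=\langle J_1',J_2\rangle-\langle J_1,J_2'\rangle$ is constant in time, so the Lyapunov spectrum is symmetric and $\chi$ is the least unstable exponent. We put $\chi_*=\chi\bar r$, and take $0<\eps_1<\chi/100$ small compared with $\eps$.

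\emph{Step 1: linearization.} Let $c$ be the geodesic of $v$. Use Fermi coordinates along $c$ to write nearby geodesics as graphs $y(t)\perp\dot c(t)$. We claim that there are $\delta_0>0$ and an invariant set of full measure, on which the following hold for $t\ge0$ with some finite $C_v$.
\begin{enumerate}
\item[(a)] We have $\|A_t(v)\|\ge C_v^{-1}e^{-(\chi+\eps_1)t}$. If the orbit of $w$ stays $\delta_0$-close to that of $v$ during $[0,t]$, then $\|A_t(w)\|\le C_ve^{-(\chi-\eps_1)t}$.
\item[(b)] If $y$ is a geodesic forward asymptotic to $c$ and $|y(0)|\le C_v^{-1}$, there is a stable Jacobi field $J$ with $|y(t)-J(t)|\le C_v|y(0)|^2e^{-1.6\chi t}$.
\end{enumerate}

The lower bound in (a) is the definition of $\chi$. For the upper bound, choose $R$ with $R^{-1}\int\log\|A_R\|\,d\mu<-\chi+\eps_1/3$. Submultiplicativity gives
\[
\log\|A_t(w)\|\le C_R+R^{-1}\int_0^t\log\|A_R(g_sw)\|\,ds.
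\]
Now use uniform continuity of $\log\|A_R\|$ and the ergodic theorem. Paths in stable horospheres do not lengthen under the flow. Integrating along such paths, we see that (a) also bounds the distance between forward asymptotic geodesics which stay sufficiently close to $c$.

In (b) we therefore have $|(y,y')(t)|\le CC_v|y(0)|e^{-(\chi-\eps_1)t}$. The geodesic equation for $y$ is the Jacobi equation with a forcing term of size $O(|(y,y')|^2)$. By Oseledets' theorem, projecting at time $s\geq 0$ to the space with exponent $\chi_i$, and then propagating to time $t\geq 0$, has norm at most $C_ve^{\chi_i(t-s)+\eps_1(s+t)}$. Solve the forced equation by variation of constants, integrating from $+\infty$ when $\chi_i>-1.7\chi$ and from $0$ otherwise. This solution is $O(|y(0)|^2e^{-1.6\chi t})$. Subtracting it from $y$ leaves a Jacobi field which is bounded for $t\ge0$, and hence stable. This proves (b) after enlarging $C_v$. Both statements also hold in reversed time.

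\emph{Step 2: choice of words.} Take $C_1$ and a set $Y_0$ of positive $\nu$-measure on which $\sum_l4^{-|l|}\omega(x_l)\le C_1$, and on which Step 1 holds at $v(x)$ in both time directions with constant $C_1$. Let $x^*$ lie in the support of $\nu|_{Y_0}$. Let $(e_p)$ be an orthonormal basis of $v^\perp$, depending continuously on $v$ near $v(x^*)$. Fix $\delta_1>0$, small in terms of $C_1$, $\delta_0$ and $x^*$.

The geodesic through $\exp(\delta_1e_p)$ with forward endpoint $\eta(x^*)$ has its backward endpoint in the open set $B^-$, where the points $\xi(x)$ are dense. By continuity there are $k_0$ and, for each $p$, a word of length $k_0$ with the following property. If $x$ agrees with $x^*$ on $[-k_0,k_0]$, putting this word in $[-k_0,0)$ produces a forward asymptotic geodesic with $|y(0)-\delta_1e_p|\le\delta_1^2$. In the same way, choose words for $[0,k_0)$ which produce backward asymptotic geodesics. Let $Y_1$ be the set of $x\in Y_0$ which agree with $x^*$ on $[-k_0,k_0]$.

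Consider the points $x\in Y_1\cap\tau^{-n}Y_1$ for which $T=S_nr(x)$ is within $\eps_1n$ of $n\bar r$. By mixing, they have measure at least $\nu(Y_1)^2/2$ for large $n$. Apply (b) at time $0$, and its reverse at time $T$. We get stable fields $J^s_p$ and unstable fields $J^u_{p'}$ such that $(J^s_p(0)/\delta_1)_p$ and $(J^u_{p'}(T)/\delta_1)_{p'}$ are almost orthonormal bases. Now
\[
\Wr(J_p^s,J_{p'}^u)=\big\langle(\UUU^s-\UUU^u)A_TJ_p^s(0),J_{p'}^u(T)\big\rangle,
\]
and $\UUU^u-\UUU^s$ is uniformly positive definite on $B$. So for some pair $(p,p')$, the absolute value of this Wronskian is comparable to $\delta_1^2\|A_T\|$. Pass to a compact set $Y$, with measure bounded below, on which a single pair works. This defines the switch, and we write $J^s,J^u$ for the two fields. In view of (a), it remains to prove
\begin{equation}\label{wronskian}
\Delta_r(x)=\Wr(J^s,J^u)+O(e^{-1.1\chi T}).
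\end{equation}

\emph{Step 3: comparison of lengths.} The geodesic $c_{ij}$ of $v(x^{ij})$ has endpoints $\xi^i$ and $\eta^j$, and $c_{00}=c$. For $P$ preceding $P'$ on $c_{ij}$, the function
\begin{equation}\label{action}
\beta_{\xi^i}(P)+d(P,P')+\beta_{\eta^j}(P')
\end{equation}
takes a constant value $I_{ij}$. Take for $P$ and $P'$ the $N$th backward and forward returns, and let $N\to\infty$. The Busemann terms cancel in the alternating sum, because returns with a common endpoint converge to each other. Hence $\Delta_r(x)=\sum(-1)^{i+j}I_{ij}$.

Put $t_1=0.4T$ and $t_2=0.6T$, and let $P_i=\exp(iJ^s(t_1))$ and $P'_j=\exp(jJ^u(t_2))$, for $i,j\in\{0,1\}$. By Lemma \ref{returns}, $c_{11}$ is $O(\theta_0^n)$-close to $c_{10}$ at time $0$ and to $c_{01}$ at time $T$. So all four geodesics stay within a uniform multiple of $\delta_1$ of $c$ on $[0,T]$. By (a) and (b), $P_i$ and $P'_j$ lie within $O(e^{-0.59\chi T})$ of $c_{ij}$. The function \eqref{action} is critical at ordered pairs on $c_{ij}$, and it has bounded Hessian where $d(P,P')\ge1$. Therefore
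\[
\Delta_r(x)=\sum_{i,j}(-1)^{i+j}d(P_i,P'_j)+O(e^{-1.18\chi T}).
\]

Let $\mathcal I$ be the index form of $c$ on $[t_1,t_2]$. A small graph $y$ has length $t_2-t_1+\frac12\mathcal I(y,y)+O(T\|y\|_{C^1}^3)$. Let $J_1$ and $J_2$ be the Jacobi fields with boundary values $(J^s(t_1),0)$ and $(0,J^u(t_2))$. The geodesic from $P_i$ to $P'_j$ minimizes length, and $iJ_1+jJ_2$ minimizes $\mathcal I$ with the same boundary values. By convexity both have $C^1$ norm $O(e^{-0.39\chi T})$. Testing each functional on the minimizer of the other gives
\[
\sum_{i,j}(-1)^{i+j}d(P_i,P'_j)=\mathcal I(J_1,J_2)+O(Te^{-1.17\chi T}).
\]
Integration by parts gives $\mathcal I(J_1,J_2)=\Wr(J_1,J_2)$. The fields $J^s-J_1$ and $J_2$ vanish at $t_1$, while $J_1$ and $J^u-J_2$ vanish at $t_2$. Hence
\[
\Wr(J^s,J^u)-\Wr(J_1,J_2)=\Wr(J^s-J_1,J^u-J_2)=O\big(|J^s(t_2)|\,|J^u(t_1)|\big).
\]
This is $O(e^{-1.18\chi T})$, which proves \eqref{wronskian}.
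\end{proof}

\begin{proposition}\label{dolgopyat}
For each $b_0>0$ there is $t_0>0$ such that, for every $A$,
\[
\|L_{ib,it}^n\|+|Z_n(ib,it)|\le C_An^{-A}\quad\text{whenever }|t|\le t_0,\ b_0\le|b|\le n^A.
\]
\end{proposition}

\begin{proof}
Put $G=-br+t\hat f$ and $\mathcal L=L_{ib,it}$. By \eqref{LY}, $\|\mathcal L^k\|\le C|b|$ for all $k$.

\emph{Step 1.} We choose $t_0$ so that for each $\eps>0$, $|b|\ge b_0$ and $|t|\le t_0$, there is a $C_\eps$-switch of length at most $C_\eps\log(2+|b|)$ on which
\begin{equation}\label{phase}
C_\eps^{-1}|b|^{-\eps}\le|\Delta_G|\le2.
\end{equation}
Apply Lemma \ref{switch} with a parameter $\eps'$ much smaller than $\eps$, and with length $\lceil\log|b|/(\chi_*-\eps')\rceil$. Then $c|b|^{-2\eps'/(\chi_*-\eps')}\le|b\Delta_r|\le1$. By \eqref{DeltaG}, $|\Delta_{\hat f}|\le C|b|^{-(\log4)/\chi_*}$. For small $\eps'$, this gives \eqref{phase} for $|t|\le1$ and $|b|\ge b_1(\eps)$. For $b_0\le|b|\le b_1(1)$, a single long switch works if $t_0$ is small. This fixes $t_0$ and settles $\eps\ge1$. For smaller $\eps$, use the switches for $\eps=1$ on the bounded range $|b|\le b_1(\eps)$.

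\emph{Step 2.} Take $\eps=1/(8A)$, $n$ large, and $N=\lfloor\sqrt n\rfloor$. Then $N$ is much larger than the length of the switch. Move the switch to position $N$, that is, let $Y'=\{(x_{l-N})_{l\ge0}:x\in Y\}\subset\Omega$. We have $\nu(Y')\ge1/C$. For $u\in\BBB$ there is a function $\Theta$ of modulus one with
\[
\mm(|\mathcal L^{3N}u|)=\int(\Theta\circ\tau^{3N})\,e^{iS_{3N}G^+}u\,d\mm.
\]
We compare the integrand at the four modifications of $x\in Y'$. The first factor is the same at all four. The values of $u$ differ by $O(2^{-N}\|u\|e^{W(x)})$. The alternating sum of $S_{3N}G^+$ differs from $\Delta_G$ only by terms whose windows have radius $k>N/2$. These total $O(|b|4^{-N})$, as in \eqref{DeltaG}. By \eqref{phase}, the four values of $e^{iS_{3N}G^+}$ thus have a sum of modulus at most $4-c|b|^{-2\eps}$.

We have $d\mm(wy)=E_w(y)\,d\mm(y)$, with $E_w$ formed from $\psi_*$. By \eqref{pieces} and \eqref{tame}, a modification changes $S_{3N}\psi_*$ and $\sum_{l<3N}\log q(x_l)$ by bounded amounts. The four images of $Y'$ are disjoint. So $\mm$ dominates a constant times the sum of the four images of $\mm|_{Y'}$. Using the cancellation on this part of $\mm$, and the triangle inequality on the rest, we get
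\[
\mm(|\mathcal L^{3N}u|)\le\int\big(1-c|b|^{-2\eps}1_{Y'}\big)|u|\,d\mm+C2^{-N}\|u\|.
\]

\emph{Step 3.} Lemma \ref{RPF} gives
\begin{equation}\label{L1}
|\mathcal L^Nu|\le L^N|u|\le\mm(|u|)u_*+C\theta^N\|u\|e^W.
\end{equation}
Apply Step 2 to $\mathcal L^Nu$. Since $|b|^{2\eps}\le n^{1/4}$, we obtain
\[
\mm(|\mathcal L^{4N}u|)\le(1-cn^{-1/4})\mm(|u|)+C|b|\theta^N\|u\|.
\]
After $\lfloor N/5\rfloor$ iterations, the $L^1(\mm)$ norm is $O(e^{-cn^{1/4}}\|u\|)$. A further $N$ steps and \eqref{L1} give such a bound for $|\cdot|_0$. Another $N$ steps and \eqref{LY} give it for the full norm, at the cost of a factor $C|b|$. The remaining steps cost another $C|b|$. Thus $\|\mathcal L^n\|=O(e^{-cn^{1/4}})$, with constants depending on $A$. As $A$ is arbitrary, \eqref{tracebound} gives the bound for $Z_n$.
\end{proof}

\section{Main Theorem}\label{s.main}

From now on we assume $\bar f=0$. We define $\sigma^2=\wp''(0)$, which is nonnegative by convexity of pressure. We will see that this agrees with the definition in Theorem \ref{A}. Both limit theorems follow from the next lemma.

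\begin{lemma}\label{esseen}
Let $X_T$ and $U_T$ be real random variables, with $\mathbb E|X_T|^3=O(T^3)$ and each moment of $|U_T|$ bounded in $T$. Let $c(z)$ be holomorphic near $0$ and real for real $z$, with $c(0)=1$. Suppose that for every $A$, uniformly for $|t|\le t_0$,
\[
\mathbb Ee^{itX_T}=c(it)\,\mathbb E\big[e^{(T+U_T)\wp(it)}1_{|U_T|\le T/2}\big]+O(T^{-A}).
\]
Then $\mathbb EX_T=O(1)$ and $\mathbb EX_T^2=\sigma^2T+O(1)$. If $\sigma>0$, then
\[
\sup_a|\mathbb P(X_T\le a\sigma\sqrt T)-\mathcal N(a)|=O(T^{-1/2}).
\]
\end{lemma}

\begin{proof}
Expanding both sides at $t=T^{-4}$ gives
\[
it\,\mathbb EX_T-\tfrac12t^2\,\mathbb EX_T^2=itc'(0)-\tfrac12t^2\sigma^2T+O(t^2),
\]
which proves the moment estimates. Let $\sigma>0$, and decrease $t_0$ if necessary. Since $\wp(it)=-\sigma^2t^2/2+O(|t|^3)$, we have
\[
|\mathbb Ee^{itX_T}-e^{-\sigma^2Tt^2/2}|\le C(|t|+T|t|^3)e^{-\sigma^2Tt^2/8}+CT^{-1}.
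\]
For $|t|\le T^{-2}$ we use instead the trivial bound $CT|t|$. The integral of the left side against $dt/|t|$ over $[-t_0,t_0]$ is then $O(T^{-1/2})$. By Esseen's inequality \cite[XVI.3]{Fe}, the distance between the distribution functions is at most this integral plus $C/(t_0\sigma\sqrt T)$.
\end{proof}

\subsection{Closed geodesics}

\begin{theorem}\label{window}
There is $t_0>0$ such that for every $A$, uniformly over $|t|\le t_0$ and intervals $I\subset[T-1,T]$,
\[
\sum_{\gamma\in\Per_RI}|\gamma|e^{\Phi(\gamma)+itF(\gamma)}=\int_Ie^{u\wp(it)}du+O(T^{-A}).
\]
\end{theorem}

\begin{proof}
Let $\mathfrak n_t$ be the complex measure on $(0,\infty)$ which places mass $|\gamma|e^{k(\Phi(\gamma)+itF(\gamma))}$ at $k|\gamma|$, for each $\gamma\not\subset K$ and $k\ge1$. The sum in the statement differs from $\mathfrak n_t(I)$ by $O(e^{-cT})$. Indeed, \eqref{gap} controls the geodesics in $K$, and \eqref{neg} together with Theorem \ref{known} controls the terms with $k\ge2$.

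The Laplace transform of $\mathfrak n_t$ is $-\partial_s\sum_nZ_n(s,it)/n$. By Lemma \ref{trace} and Proposition \ref{identify}, there is $b_0>0$ such that this equals $(s-\wp(it))^{-1}$ plus a bounded holomorphic function on $|s|<3b_0$, uniformly for small $t$. Taking $t=0$ and $s=1/T$ gives $\mathfrak n_0(0,T]=O(T)$. So $\mathfrak n_t-e^{u\wp(it)}1_{u>0}\,du$ is a tempered distribution. Let $\Psi_t(b)$ be its Fourier transform. Choose $t_0$ as in Proposition \ref{dolgopyat}, and so small that $|\wp(it)|<b_0/2$. We claim that $\Psi_t$ is smooth, with
\begin{equation}\label{Psi}
|\Psi_t^{(j)}(b)|\le C_j(1+|b|)\quad\text{for all }j\ge0.
\end{equation}
For $|b|<2b_0$ this follows by letting $\re s\downarrow0$. For $|b|>b_0$ we transform the series in $n$ term by term; this is valid for distributions, since the partial sums are dominated by $\mathfrak n_0$. We have $|Z_n(s,it)|\le Z_n(\re s,0)\le C$ for $|\re s|\le c/n$. Cauchy's estimate gives $|\partial_b^jZ_n(ib,it)|\le C_jn^j$. Interpolating with Proposition \ref{dolgopyat} on unit intervals, by the Landau--Kolmogorov inequality, improves this to $C_{j,A}n^{-A}$ when $b_0\le|b|\le n^A$. With $A=j+1$ we get
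\[
\sum_n\frac1n|\partial_b^{j+1}Z_n(ib,it)|\le C+C\sum_{n\le|b|^{1/A}}n^j\le C(1+|b|),
\]
which proves \eqref{Psi}.

Let $\phi$ be smooth and supported in $[-2,2]$. Fourier inversion and $j$ integrations by parts now give
\[
\int\phi(u-T)\,d\mathfrak n_t(u)=\int\phi(u-T)e^{u\wp(it)}du+O(T^{-j}\|\phi\|_{C^3}).
\]
Smooth the indicator of $I$ at scale $T^{-A}$, and take $j\ge4A$. The error from smoothing is bounded by the same formula with $t=0$, applied to bumps of width $O(T^{-A})$ at the ends of $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(3)]
Let $P_0$ be the pressure of the original potential. By partial summation, we may insert the factor $Te^{P_0(u-T)}/u$, where $u$ is the length, on both sides of Theorem \ref{window}. Take $I=(T-\delta,T]$ and divide by the case $t=0$. Since $1/\delta$ grows at most polynomially, we obtain for every $A'$
\[
\int e^{itF(\gamma)}dm_{T,\delta}=\mathbb Ee^{(T+U_T)\wp(it)}+O(T^{-A'}),
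\]
where $T+U_T$ has density proportional to $e^{P_0u}/u$ on $I$. Apply Lemma \ref{esseen}.
\end{proof}

\subsection{The equilibrium state}
An orbit segment begins and ends in the middle of an excursion. The next lemma allows for this.

\begin{lemma}\label{ends}
For $G,H,H'$ in a small ball about $0$ in $\HHH$,
\[
\int e^{S_nG+H+H'\circ\tau^n}d\nu=c(G,H,H')\Lambda_{\psi_*+G^+}^n+O(\theta^n),
\]
where $c$ is bounded and holomorphic.
\end{lemma}

\begin{proof}
Expand each function in the exponent as in \eqref{pieces}, and group the terms according to the left end $j$ of their windows. The exponent becomes $\sum_{j\le n}\psi_j\circ\tau^j$, with each $\psi_j$ small in $\PPP$. Put $\mathcal L_j=L_{\psi_*+\psi_j}$. The partial sums are bounded by a small multiple of $\sum_{l=0}^n\omega(x_l)$, whose exponential is integrable by \eqref{onestep}. So the integral equals
\[
\lim_{J\to\infty}\mm\big((\mathcal L_n\cdots\mathcal L_1)(\mathcal L_0\cdots\mathcal L_{-J})u_*\big).
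\]
For $1\le j\le n$, the function $\psi_j$ depends only on $n-j$, and is within $O(2^{j-n})$ of $G^+$. For $j\le0$, it has norm $O(2^j)$, and is within $O(2^{j-n})$ of a function independent of $n$. We apply Lemma \ref{products} to each bracket. The second has a limit as $J\to\infty$, which is independent of $n$ up to $O(2^{-n})$. The first, divided by $\Lambda_{\psi_*+G^+}^n$, converges at a uniform exponential rate. On a small ball this eigenvalue is close to $1$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(2) and of the existence of the limit in (1)]
Put $\mathcal M(u,z)=\int e^{zF(v,u)}d\mu$. Write $\mu$ as a suspension, and split the Laplace transform $\int_0^\infty e^{-su}\mathcal M(u,z)\,du$ according to the number $n$ of returns. The term $n=0$ is holomorphic near $(0,0)$, because $r$ has an exponential moment. With $G^{[u]}=-sur+zf^{[u]}$, the term for $n\ge1$ is
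\[
\frac1{\bar r}\int_0^1\!\!\int_0^1\!\!\int r\cdot(r\circ\tau^n)\exp\big(S_nG^{[1]}-G^{[u]}+G^{[u']}\circ\tau^n\big)\,d\nu\,du\,du'.
\]
Apply Lemma \ref{ends} with $H=\zeta r-G^{[u]}$ and $H'=\zeta'r+G^{[u']}$, and differentiate in $\zeta$ and $\zeta'$ at $0$. The $n$th term is thus $\tilde c(s,z)\Lambda(s,z)^n+O(\theta^n)$, with $\tilde c$ holomorphic. By Proposition \ref{identify}, the Laplace transform is $c(z)/(s-\wp(z))$ plus a function holomorphic near $(0,0)$. Here $c$ is real for real $z$, and $c(0)=1$ since $\mathcal M(u,0)=1$.

So the bounded function $(\mathcal M(u,it)-c(it)e^{u\wp(it)})1_{u>0}$ has a Fourier transform which is smooth on a fixed interval about $0$, uniformly for small $t$. Let $U$ be independent of $v$, with a Schwartz density whose Fourier transform is supported inside that interval. Fourier inversion and integration by parts show that $X_T=F(v,T+U)$ satisfies Lemma \ref{esseen} with $U_T=U$.

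It remains to remove $U$. Put $X'_T=F(v,T)$, so that $|X_T-X'_T|\le\|f\|_\infty|U|$. This gives $\mathbb E(X'_T)^2/T\to\sigma^2$. Suppose $\sigma>0$. For $a\in\RR$ and $R\ge1$, independence and the conclusion of Lemma \ref{esseen} give
\[
\mathbb P(|X'_T-a|\le R)\,\mathbb P(|U|\le R)\le\mathbb P(|X_T-a|\le CR)\le CRT^{-1/2}.
\]
Thus $\mathbb P(|X'_T-a|\le R)\le C(1+R)T^{-1/2}$ for all $R\ge0$. Conditioning on $U$, we conclude that
\[
|\mathbb P(X'_T\le a)-\mathbb P(X_T\le a)|\le\mathbb P\big(|X'_T-a|\le\|f\|_\infty|U|\big)\le CT^{-1/2}.\qedhere
\]
\end{proof}

\section{Verifying positivity of the variance}\label{s.var}

\begin{proof}[Proof of the criterion in Theorem \ref{A}(1)]
If $F(\gamma)=c|\gamma|$ for some $c\in\RR$ and all regular $\gamma$, then $Z_n(s,z)=Z_n(s-cz,0)$. Hence $\wp(z)=cz$ and $\sigma=0$.

Conversely, suppose $\sigma=0$, and put $\psi=\hat f^+$, so that $\int\psi\,d\nu=0$. Differentiating the identities $\Lambda(\wp(z),z)=1$ and $\int e^{zS_n\psi}d\nu=\mm(L_{0,z}^nu_*)$ twice gives
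\[
\lim_{n\to\infty}\frac1n\int(S_n\psi)^2d\nu=\partial_z^2\Lambda(0,0)=\bar r\sigma^2=0.
\]
We use Gordin's martingale decomposition. The operator $\mathcal Qu=L(u_*u)/u_*$ is the adjoint of composition with $\tau$, and has norm one on each $L^p(\nu)$. The function $L(u_*\psi)=\partial_zL_{0,z}u_*|_{z=0}$ lies in $\BBB$ and has $\mm$-integral zero. So $\mathcal Q^j\psi\to0$ exponentially in $L^1(\nu)$, and also in $L^2(\nu)$ because $\psi\in L^4(\nu)$.

Let $u=\sum_{j\ge1}\mathcal Q^j\psi$ and $\tilde\psi=\psi+u-u\circ\tau$. Then $\mathcal Q\tilde\psi=0$, so the functions $\tilde\psi\circ\tau^j$ are orthogonal, and the limit above equals $\int\tilde\psi^2d\nu$. Hence, for $\mm$-almost every $x$, we have $\tilde\psi(wx)=0$ for all words $w$. Since $u_*u\in\BBB$ and $u_*>0$, \eqref{cont} shows that $\tilde\psi$ vanishes everywhere. Thus $F(\gamma)=0$ for every closed geodesic which meets $B$.

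Now let $\gamma$ be any regular closed geodesic. Choose $\eta>0$ so that $\{\lambda>\eta\}$ contains $v_0$ and a vector of $\gamma$. By \cite[Theorem 4.1 and Lemma 4.7]{BCFT}, for every small $\eps>0$, two orbit segments with ends in this set are $\eps$-shadowed in turn by a closed orbit, with transition times bounded in terms of $\eta$ and $\eps$. Apply this to $n$ laps of $\gamma$ and a short segment at $v_0$. The resulting closed orbit meets $\mathcal O$, so $f$ has average zero on it. Letting $n\to\infty$ and then $\eps\to0$ gives $F(\gamma)=0$.
\end{proof}

\begin{remark}\label{cylinder}
Let $M$ be a rank one surface containing a flat cylinder $[0,1]\times S^1$. Take a nonzero $\phi\in C_c^\infty(0,1)$ with integral zero. Let $f(v)=\phi(u)$ when $\pi v\in\{u\}\times S^1$, and $f=0$ elsewhere. A regular geodesic which enters the cylinder crosses it at a constant angle. So $F(\gamma)=0$ for every regular $\gamma$, and $\sigma=0$. However, $f$ has nonzero average on some of the singular geodesics $\{u\}\times S^1$. So $f$ is not the sum of a constant and the derivative of a continuous function along the flow.
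\end{remark}

\section{Consequences of the main result}\label{s.ext}

\subsection{Counting closed geodesics}
Apply Theorem \ref{window} with $\varphi=-h$ and $t=0$. For $0<\delta\le1$, partial summation gives
\begin{equation}\label{count}
\#\Per_R(T-\delta,T]=\int_{T-\delta}^T\frac{e^{hu}}u\,du+O(e^{hT}T^{-A}).
\end{equation}
Summing over unit intervals proves Theorem \ref{B}.

\subsection{Uniformly regular closed geodesics}
In \cite{TW}, the measure $m_l$ is uniform on a set containing one vector from each $\gamma\in\Per_R(T_l-\delta_l,T_l]$ on which $\lambda$ has average at least $\eta$. The constant $\eta$ is chosen so that at most $e^{h'T_l}$ geodesics are discarded, for some $h'<h$ \cite[\S2.4]{TW}. Suppose $\delta_l\ge T_l^{-A}$ for some $A$. By \eqref{count}, the discarded proportion is exponentially small. Also $F(v,T_l)-T_l\bar f=F(\gamma)-|\gamma|\bar f+O(\delta_l)$ for $v\in\gamma$.

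Theorem \ref{A} therefore shows that the lower dynamical variance of $(m_l)$ defined in \cite{TW} equals the variance $\sigma^2$ for $\mukbm$. So the hypothesis of \cite[Theorem 1]{TW} holds exactly when $f$ has different averages around two regular closed geodesics. In that case the measures $m_l$ already satisfy the CLT, with error $O(T_l^{-1/2})$.

\subsection{Sharpness of the rate}\label{s.sharp}
Let $M$ be a closed orientable hyperbolic surface and $\varphi=0$. Let $f$ be a closed, non-exact one-form with integer periods. Reversal of geodesics gives $\bar f=0$, and $\sigma>0$ by Theorem \ref{A}(1). Each $F(\gamma)$ is an integer, so the distribution function in Theorem \ref{A}(3) is constant on $[0,1/(\sigma\sqrt T))$. Its distance from $\mathcal N$ is therefore at least $cT^{-1/2}$.

\end{document}
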